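# Localization at the source and the Campana–Peternell conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Campana–Peternell conjecture, in every dimension and characteristic, for varieties that admit a torus action with finitely many fixed points. This includes all spherical varieties. Over $\mathbb C$ we also prove it for varieties of complexity at most three, and show that a counterexample of minimal dimension admits no faithful action of a two-dimensional torus.

## 1. Introduction

Varieties are irreducible and defined over an algebraically closed field $k$. A *flag variety* is a projective variety that is homogeneous, with smooth stabilizers, under a smooth connected affine group. A point is allowed.

Campana and Peternell [CP] conjectured that a complex Fano manifold with nef tangent bundle is a flag variety. The same question in positive characteristic is posed in [KW]. A smooth projective variety $X$ is *convex* if $f^*T_X$ is globally generated for all $f:\mathbb P^1\to X$. Pandharipande [Pa] asked whether every convex rationally connected complex variety is homogeneous.

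### Previous results

Over $\mathbb C$, the conjecture is known in dimension at most five by work of Campana–Peternell, Mok, Hwang, Watanabe and Kanemitsu; see [Ka] and the survey [MOSWW]. A 2026 preprint [OAI] treats dimension six. In the presence of a group action, the following cases are known:

* toroidal spherical varieties and horospherical varieties (Q. Li [Li1, Li2]);
* Picard number one, with a $\mathbb C^*$-action of bandwidth one (Occhetta–Romano–Solá Conde [ORS]);
* Picard number one, with an equalized $\mathbb C^*$-action having an isolated extremal fixed point (Occhetta–Solá Conde [OS]).

In positive characteristic there are results in low dimension [TW] and for Frobenius-liftable varieties [KW]. Pandharipande's question is settled for complete intersections [Pa]. To my knowledge, both problems were open for general spherical varieties, even over $\mathbb C$.

### New results

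**Theorem A.** *Let a torus $T$ act on a smooth projective variety $X$, in any characteristic. Then $X$ is a flag variety if and only if both of the following hold.*

1. *If $f:\mathbb P^1\to X$ is the normalization of the closure of a one-dimensional $T$-orbit, then $f^*T_X$ is globally generated.*
2. *Every component of $X^T$ is a flag variety with globally generated normal bundle.*

Condition 2 is automatic for isolated fixed points, which gives the following.

**Corollary B.** *Let $X$ be a smooth projective variety admitting a torus action with finitely many fixed points. If $T_X$ is nef, or merely if $X$ is convex, then $X$ is a flag variety.*

A maximal torus of a connected reductive group has finitely many fixed points in each orbit of the group. So Corollary B applies whenever such a group acts with finitely many orbits. In particular it applies to **every smooth projective spherical variety**.

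**Theorem C.** *Let a torus $T\neq1$ act on a complex Fano manifold $X$ with nef tangent bundle. Suppose that, for every subtorus $T'$ of codimension one, every Fano component of $X^{T'}$ is a flag variety. Then $X$ is a flag variety.*

The *complexity* of an action of a connected reductive group is the minimal codimension of an orbit of a Borel subgroup. Spherical varieties have complexity zero.

**Corollary D.** *Work over $\mathbb C$.*

* (a) *A counterexample of minimal dimension to the Campana–Peternell conjecture admits no faithful action of $(\mathbb C^*)^2$.*
* (b) *The conjecture holds for varieties with an action of a connected reductive group of complexity at most $3$, or of a torus of complexity at most $4$.*

With [OAI], both bounds in (b) increase by one. That preprint is not otherwise used. We do not prove the full conjecture, and the results of [ORS, OS] on one-dimensional tori are complementary to ours.

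### Method

The key idea is the "localization at $S$" of Luna [Lu], as developed in all characteristics by Knop [Kn1, §§4–5]. One replaces a variety by the source of the open Białynicki-Birula cell of a well-chosen cocharacter, and transfers information back from the source.

Knop applies this to colors and spherical roots. We apply it to sections of nef bundles, whose top two weight levels can be recovered from the source. The top level produces a root system. Repeated localization along its coroots then produces vector fields of all the remaining weights.

Several ingredients have precedents. Weight estimates for local cohomology go back to Kempf [Ke] and Teleman [Te]. Obtaining automorphisms from extremal weights is in the spirit of Demazure [De] and Buczyński–Wiśniewski [BW]. Testing nefness on invariant curves follows Hering–Mustață–Payne [HMP].

We use these standard facts about flag varieties. They are rational and have globally generated tangent bundles. Their nef line bundles are globally generated and have no higher cohomology (Kempf vanishing; see [Ja]). Fixed components of torus actions on them are flag varieties. We also use that a diagonalizable group scheme acting on a smooth variety has smooth fixed locus [CGP, A.8.10].

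## 2. Localization of nef bundles

In this section $Y$ is a smooth projective $T$-variety, $\lambda$ is a cocharacter of $T$, and $E$ is a $T$-equivariant vector bundle on $Y$.

We write $V_\mu$ for the part of $V$ of $T$-weight $\mu$, and $V[j]$ for the part of $\lambda$-weight $j$. Let $\operatorname{wt}(E)$ be the finite set of weights of the fibres $E_q$, $q\in Y^T$. We call $E$ **$\mu$-generated** if
$$H^0(Y,E)_\mu\longrightarrow (E_q)_\mu$$
is surjective for every $q\in Y^T$.

### Cells and curves

Let $F_0,\dots,F_r$ be the components of the fixed locus of $\lambda$. Decompose $T_Y|_{F_i}=N_i^+\oplus T_{F_i}\oplus N_i^-$ by the sign of the $\lambda$-weight, and put
$$C_i=\{y:\lim_{\tau\to0}\lambda(\tau)y\in F_i\}.$$
By [BB1, BB2], the limit map $\pi_i:C_i\to F_i$ is an affine space bundle. The normal bundle of $F_i$ in $C_i$ is $N_i^+$, and that of $C_i$ in $Y$ restricts to $N_i^-$ on $F_i$. We can number the cells so that each $U_i=C_0\cup\dots\cup C_i$ is open.

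The *source* $S=F_0$ is the only component with $N_i^-=0$. Call $i$ *special* if $N_i^-$ is a line bundle of $\lambda$-weight $-1$. For generic $\lambda$, the $F_i$ are the components of $Y^T$.

Let $q\in Y^T\cap F_i$. The set of points tending to $q$ as $\tau\to\infty$ is $T$-equivariantly isomorphic to $(N_i^-)_q$. Hence each eigenvector $u\in (N_i^-)_q$, say of weight $-\alpha$, gives an equivariant *descending curve*
$$f:\mathbb P^1\to Y,\qquad f(\infty)=q,\qquad df(T_\infty\mathbb P^1)=ku.$$
The coordinate $t$ on $\mathbb P^1$ has weight $-\alpha$, and $\langle\alpha,\lambda\rangle\geq1$. Put $q'=f(0)\in Y^T$.

The $\lambda$-weight of an ample linearized line bundle is strictly larger at $q'$ than at $q$. Thus successive descents end in $S$, and we can argue by *induction along descents*. We will use the following observation:

$(*)$ If a section $s$ of $f^*E$ has weight $\mu$ and vanishes to order exactly $j$ at $0$, then $t^{-j}s$ is a regular section of weight $\mu+j\alpha$ that is nonzero at $0$. In particular $\mu+j\alpha\in\operatorname{wt}(E)$.

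For the rest of this section assume that
$$\langle\chi,\lambda\rangle\le m\quad\text{for all }\chi\in\operatorname{wt}(E).$$
Every $F_i$ contains a $T$-fixed point, so all $\lambda$-weights of $E|_{F_i}$ are at most $m$.

**Lemma 1.**

(a) *For $i>0$, the group $H^p_{C_i}(U_i,E)[j]$ vanishes if $j\ge m$. Moreover*
$$H^p_{C_i}(U_i,E)[m-1]=\begin{cases}H^{p-1}(F_i,E[m]\otimes N_i^-)&\text{if $i$ is special,}\\0&\text{otherwise.}\end{cases}$$

(b) *We have $H^p(Y,E)[j]=0$ for $j>m$, and restriction gives $H^p(Y,E)[m]\cong H^p(S,E[m])$.*

*Proof.* Let $N$ be the normal bundle of $C_i$ and $c$ its rank. The only nonzero local cohomology sheaf is $\mathcal H^c_{C_i}(E)$. It has an increasing exhaustive filtration with quotients
$$E|_{C_i}\otimes\det N\otimes(\operatorname{Sym}^aN^\vee)^\vee,\qquad a\geq0.$$
Push these forward by the affine map $\pi_i$ and filter by powers of the ideal of $F_i$. The resulting graded pieces are
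$$E|_{F_i}\otimes\det N_i^-\otimes\bigl(\operatorname{Sym}^a(N_i^-)^\vee\bigr)^\vee\otimes\operatorname{Sym}^b(N_i^+)^\vee,\qquad a,b\ge0.$$
Only finitely many contribute to any given $\lambda$-weight, and their weights are at most $m-c-a-b$. For $i>0$, weight $m-1$ can occur only when $i$ is special and $a=b=0$. This proves (a).

By (a), restriction from $Y$ to $U_0$ is an isomorphism on cohomology in weights $\geq m$. The graded pieces of $\pi_{0*}E$ are $E|_S\otimes\operatorname{Sym}^b(N_0^+)^\vee$, which gives (b). ∎

For special $i$, the boundary map
$$H^0(U_{i-1},E)[m-1]\to H^0(F_i,E[m]\otimes N_i^-)$$
has a concrete meaning. A section of weight $m-1$ has at most a simple pole along the divisor $C_i$, and its image is its polar part restricted to $F_i$.

**Lemma 2 (top level).** *Let $E$ be nef and $\langle\mu,\lambda\rangle=m$. If the bundle $E[m]$ on $S$ is $\mu$-generated, then so is $E$.*

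*Proof.* At points of $S^T$ use Lemma 1(b). For $q\in Y^T\setminus S$, take a descending curve $f$. Since $f^*E$ is globally generated, any $v\in(E_q)_\mu$ equals $s(\infty)$ for a section $s$ of weight $\mu$. By induction along descents, some $\tilde s\in H^0(Y,E)_\mu$ has $\tilde s(q')=s(0)$. By $(*)$ we have $s-f^*\tilde s=0$. Thus $\tilde s(q)=v$. ∎

**Lemma 3 (next level).** *Let $E$ be nef and $\langle\mu,\lambda\rangle=m-1$. Assume:*

* *There is a nonzero $e\in H^0(Y,E)_\beta$, with $\langle\beta,\lambda\rangle=m$, such that $e(q)$ spans $E_q[m]$ for every $q\in Y^T$.*
* *For each special $i$, the line bundle $N_i^-$ is globally generated and $H^1(F_i,N_i^-)=0$.*

*If the bundle $E[m-1]$ on $S$ is $\mu$-generated, then so is $E$.*

*Proof.* The locus in $F_i$ where $e$ fails to generate $E[m]$ is closed and $T$-stable. It has no fixed point, so it is empty. Hence on each $F_i$, either $E[m]=0$ or $e$ trivializes $E[m]$. On $S$ the second alternative holds, by Lemma 1(b).

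*Step 1: functions with prescribed poles.* Lemma 1(b) for $-\lambda$ gives $H^1(Y,\mathcal O)[-1]=0$. Consider the part of weight $-1$ of the exact sequence
$$H^0(U_{i-1},\mathcal O)\to H^1_{C_i}(U_i,\mathcal O)\to H^1(U_i,\mathcal O)\to H^1(U_{i-1},\mathcal O)\to H^2_{C_i}(U_i,\mathcal O).$$
Its last term vanishes by Lemma 1(a) and the second assumption. Descending induction on $i$ gives $H^1(U_i,\mathcal O)[-1]=0$ for all $i$.

Consequently, for special $i$, every $\sigma\in H^0(F_i,N_i^-)$ is the polar part of some $\psi_\sigma\in H^0(U_{i-1},\mathcal O)[-1]$. Having nonzero weight, $\psi_\sigma$ vanishes on $F_0,\dots,F_{i-1}$.

*Step 2: extension.* Let $s\in H^0(U_{i-1},E)[m-1]$. If $i$ is not special, $s$ extends to $U_i$. If $i$ is special, the polar part of $s$ has the form $e\otimes\sigma$, and $s-\psi_\sigma e$ extends to $U_i$. Iterating, we obtain:

> Every section in $H^0(U_i,E)[m-1]$ agrees on $F_0\cup\dots\cup F_i$ with a global section.

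*Step 3: points of the source.* On $S$ there is an exact sequence
$$0\to(\pi_{0*}\mathcal O)[-1]\xrightarrow{\ e\ }(\pi_{0*}E)[m-1]\to E[m-1]\to0.$$
The first term has no $H^1$, by Step 1. Together with Step 2, this shows that every section of $E[m-1]$ on $S$ extends to $Y$. So $\mu$-generation holds at points of $S^T$.

*Step 4: the other fixed points.* Let $q\in Y^T\cap F_i$ with $i>0$, and use induction along descents. Let $\varphi$ be a linear form on $E_q$ that kills all weight spaces other than $(E_q)_\mu$, and all values of global sections. We must show $\varphi=0$.

Define a linear form $\ell$ on $(N_i^-)_q$ as follows. If $e(q)\ne0$, put $\ell=0$. If $e(q)=0$, put $\ell=\varphi\circ d_qe$, where $d_qe:T_qY\to E_q$ is the derivative of $e$. The kernel of $\ell$ is $T$-stable.

We claim that $\ker\ell\ne0$. Otherwise $(N_i^-)_q$ is a line, $e(q)=0$, and $\ell\neq0$. This line has weight $\mu-\beta$, so $i$ is special. Also $E[m]=0$ on $F_i$. Hence $H^0(C_i,E)[m]=0$, and $e$ vanishes along $C_i$.

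Choose $\sigma\in H^0(F_i,N_i^-)$ with $\sigma(q)\ne0$. Then $\psi_\sigma e$ is regular on $U_i$, and its value at $q$ spans $d_qe((N_i^-)_q)$. By Step 2 this is the value of a global section. Since $\varphi$ does not kill it, we have a contradiction. This proves the claim.

Choose an eigenvector $u\in\ker\ell$, of weight $-\alpha$, and let $f$ be its descending curve. Given $v\in(E_q)_\mu$, choose $s$ and $\tilde s$ as in the proof of Lemma 2. Then $s_1=s-f^*\tilde s$ has weight $\mu$ and vanishes at $0$. Moreover $\varphi(v)=\varphi(s_1(\infty))$.

Suppose $s_1\neq0$. By $(*)$, it vanishes to order one at $0$, and $\mu+\alpha=\beta$. Again by $(*)$, a section of weight $\beta$ is determined by its value at $0$. Therefore $s_1=c\,t\,f^*e$ for some $c\in k^*$. Regularity at $\infty$ forces $e(q)=0$, and then $s_1(\infty)$ is a multiple of $d_qe(u)$. This vector is killed by $\varphi$.

In every case $\varphi(v)=0$, so $\varphi=0$. ∎

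## 3. A root system from the extremal weights

Sections 3–5 prove Theorem A. Its conditions are necessary by the standard facts in §1. We assume them and argue by induction on $\dim X$.

### Reductions

*The bundle $T_X$ is nef.* Apply Borel's fixed point theorem in the Hilbert scheme of $\mathbb P(T_X)$. It shows that every curve in $\mathbb P(T_X)$ is numerically equivalent to an effective sum of $T$-stable curves. Each of these maps to a point, to a curve in $X^T$, or to the closure of a one-dimensional orbit. The pullback of $T_X$ to its normalization is globally generated, so $\mathcal O(1)$ has nonnegative degree on it.

*We may enlarge $T$.* The open cell of a generic cocharacter shows that $X$ is rational. Hence $G=(\operatorname{Aut}^0X)_{\rm red}$ preserves the class of an ample line bundle and is affine. Replace $T$ by a maximal torus of $G$ containing its image. Condition 1 persists by nefness. Condition 2 persists because the new fixed components are fixed components in the old ones, and $T_X$ is globally generated on them.

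If $T=1$ there is nothing to prove, so assume $T\neq1$. Put $\mathfrak g=\operatorname{Lie}G\subseteq H^0(X,T_X)$.

*The induction hypothesis applies to fixed loci.* Let $Y\neq X$ be a component of the fixed locus of a subtorus. Then $T_Y$ is a direct summand of $T_X|_Y$, and the components of $Y^T$ are components of $X^T$. Thus $Y$ satisfies conditions 1 and 2, so it is a flag variety.

A **pair** $(Y,E)$ will mean a component $Y$ of the fixed locus of a subtorus, possibly $Y=X$, together with an equivariant direct summand $E$ of $T_X|_Y$. Such an $E$ is nef.

**Lemma 4.** *If $(Y,E)$ is a pair and $\mu$ is a vertex of the convex hull of $\operatorname{wt}(E)$, then $E$ is $\mu$-generated.*

*Proof.* Choose a generic $\lambda$ whose maximum on $\operatorname{wt}(E)$ is attained only at $\mu$. Its source in $Y$ is a component of $X^T$, on which $T_X$ is globally generated. Apply Lemma 2. ∎

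### The weight polytope

Let $\Delta=\operatorname{wt}(T_X)\setminus\{0\}$. Let $\Pi$ be its convex hull and $\Phi$ the set of vertices of $\Pi$. Since $T$ acts faithfully, $\Delta$ spans the real character space.

We have $\Pi=-\Pi$. Indeed, let $\mu\in\Delta$ occur at $q$. For a suitable $\lambda$ there is a descending curve with tangent weight $\mu$ at $q$. Some eigenfunction in a system of local coordinates at $q'$ pulls back to a nonzero multiple of $t^j$, with $j\geq1$. Thus $-j\mu\in\Delta$, and $-\mu\in\Pi$. In particular $0\in\Pi$.

Lemma 1(b), applied to generic cocharacters, now gives:

* **(H1)** All weights of $H^p(X,T_X)$ lie in $\Pi$.
* **(H2)** For $\beta\in\Phi$ there is a component $S$ of $X^T$ with $H^p(X,T_X)_\beta=H^p(S,(T_X|_S)_\beta)$.

The next lemma is needed only in positive characteristic.

**Lemma 5.** *If $H^1(X,T_X)_{n\mu}=0$ for all $n\ge2$, then $H^0(X,T_X)_\mu=\mathfrak g_\mu$.*

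*Proof.* Give $\varepsilon$ weight $-\mu$. A vector field of weight $\mu$ defines an equivariant automorphism of $X$ over $k[\varepsilon]/(\varepsilon^2)$. Since $T$ is linearly reductive, the obstruction to lifting equivariantly from $k[\varepsilon]/(\varepsilon^n)$ to $k[\varepsilon]/(\varepsilon^{n+1})$ lies in
$$(H^1(X,T_X)\otimes\varepsilon^n)^T=H^1(X,T_X)_{n\mu}=0.$$
So the vector field is tangent to a $k[[\varepsilon]]$-point of $\operatorname{Aut}^0X$. That point factors through $G$, because $k[[\varepsilon]]$ is reduced. ∎

Let $R_u$ be the unipotent radical of $G$. We identify $T$ with its image in the reductive group $\bar G=G/R_u$.

**Lemma 6.** *Let $\mu\in\Delta$ with $2\mu\notin\Pi$. Suppose $T_X$ is $\mu$-generated and $(-\mu)$-generated. Then $\mu$ is a root of $\bar G$, and there is $e_\mu\in\mathfrak g_\mu$ such that $e_\mu(q)$ spans $(T_qX)_\mu$ for every $q\in X^T$.*

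*Proof.* No $n\mu$ with $|n|\geq2$ lies in $\Pi$. By (H1) and Lemma 5, the maps $\mathfrak g_{\pm\mu}\to(T_qX)_{\pm\mu}$ are surjective. Root spaces of $\bar G$ are one-dimensional. It therefore suffices to show that every $e\in(\operatorname{Lie}R_u)_\mu$ vanishes on $X^T$.

We use the following consequence of [CGP, 3.3.6 and 3.3.8]. Let $T$ act on a smooth connected affine group whose Lie algebra has no weights $n\mu$ with $n\geq2$. Then each nonzero vector of weight $\mu$ is tangent to a subgroup $\mathbb G_a$ on which $T$ acts through $\mu$.

Suppose $e(q)\ne0$, and let $V\subseteq R_u$ be such a subgroup for $e$. The closure of $Vq$ is a $T$-stable curve $\Gamma=Vq\cup\{y\}$, and $y$ is its only $V$-fixed point. The curve lies in the smooth fixed locus $X'$ of the group scheme $\ker\mu$. The weights of $T_yX'$ belong to $\{0,\pm\mu\}$.

Choose $\lambda$ with $\langle\mu,\lambda\rangle>0$. The set of points of $X'$ tending to $y$ as $\tau\to\infty$ is equivariantly isomorphic to $(T_yX)_{-\mu}$. Since $T$ acts on this space by scalars, its closed irreducible $T$-stable curves are lines through the origin. One of them is $\Gamma\setminus\{q\}$.

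Choose $e'\in\mathfrak g_{-\mu}$ with $e'(y)$ spanning this line, and a corresponding subgroup $V'\subseteq G$. The orbit $V'y$ is also such a line, with the same tangent at $y$. Hence $V'$ preserves $\Gamma$ and moves $y$.

Let $H$ be the reduced identity component of the stabilizer of $\Gamma$ in $R_u$. It is unipotent and contains $V$, so its fixed set in $\Gamma$ is exactly $\{y\}$. But $V'$ normalizes $H$, and must therefore fix $y$. This is a contradiction. ∎

By Lemmas 4 and 6, every $\beta\in\Phi$ is a root of $\bar G$ and has a vector field $e_\beta$ as in Lemma 6.

The set $\Phi$ is stable under $N_G(T)$, hence under the Weyl group of $\bar G$. It spans the character space, so it meets every irreducible component of the root system. Within a component its elements have a single length, because short roots lie in the convex hull of long roots. We may thus choose a Weyl-invariant inner product such that
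$$(\beta,\beta)=2,\qquad(\chi,\beta)=\langle\chi,\beta^\vee\rangle\in\mathbb Z$$
for all $\beta\in\Phi$ and all characters $\chi$.

**Lemma 7.** *Let $\chi$ be a character of $T$.*

(a) *If $\chi\neq0$, then $|\chi|^2\ge\frac12$, with equality only if $2\chi\in\Phi$.*

(b) *If $\chi\in\Pi$, $\beta\in\Phi$ and $\chi\ne\beta$, then $(\chi,\beta)\le1$.*

(c) *If $\chi\in\Pi\setminus\Phi$, then $|\chi|^2\le1$.*

*Proof.* For (a), some $\beta\in\Phi$ has $(\chi,\beta)\geq1$; apply Cauchy–Schwarz. For (b), use $|\chi|^2\le2$, Cauchy–Schwarz and integrality. For (c), write $\chi$ as a convex combination of elements of $\Phi$, pair with $\chi$, and apply (b). ∎

## 4. Generation in every nonzero weight

**Proposition 8.** *For every $\mu\in\Delta$ and every pair $(Y,E)$, the bundle $E$ is $\mu$-generated.*

*Proof.* We treat all $\mu$ with $|\mu|^2>\frac12$ in a first round, and those with $|\mu|^2=\frac12$ in a second. In each round we use induction on the rank of $E$.

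We may assume that $\mu\in\operatorname{wt}(E)$. By Lemma 4 we may also assume that $\mu$ is not a vertex of the convex hull of $\operatorname{wt}(E)$. Then the set
$$A=\{\nu\in\operatorname{wt}(E)\setminus\{\mu\}:(\nu,\mu)\ge|\mu|^2\}$$
is nonempty.

It suffices to find $\nu\in A$ satisfying the hypotheses of Lemma 6, and a cocharacter $\lambda$, such that:

$(**)$ The maximum $m$ of $\lambda$ on $\operatorname{wt}(E)$ is attained only at $\nu$, and $\langle\mu,\lambda\rangle=m-1$.

Indeed, the projection of $e_\nu|_Y$ to $E$ then satisfies the first assumption of Lemma 3. For special $i$, the variety $F_i$ is a flag variety by the induction on $\dim X$. The line bundle $N_i^-$ is nef, being a summand of $T_X|_{F_i}$. So the second assumption holds too. Lemma 3 reduces the assertion to the pair $(S,E[m-1])$, which has smaller rank.

*Case 1: there is $\nu\in A\cap\Phi$.* Lemma 7(b) gives $(\mu,\nu)=1$, and shows that $(**)$ holds for $\lambda=\nu^\vee$ and $m=2$.

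*Case 2: $A\cap\Phi=\varnothing$.* For every $\nu\in A$, Lemma 7 gives
$$\tfrac12\le|\nu-\mu|^2\le|\nu|^2-|\mu|^2\le1-\tfrac12.$$
Equality holds throughout. Hence $|\mu|^2=\frac12$ and $|\nu|^2=1$, and
$$\beta=2\mu,\qquad\gamma_\nu=2(\nu-\mu)$$
are orthogonal elements of $\Phi$. In particular, this case does not occur in the first round.

Fix $\nu\in A$. By the first round, $T_X$ is $\nu$-generated and $(-\nu)$-generated; the latter is vacuous if $-\nu\notin\Delta$. Also $|2\nu|^2=4$, so $2\nu\notin\Pi$. Thus Lemma 6 applies to $\nu$.

Take $\lambda=2\beta^\vee+\gamma_\nu^\vee$. It has value $3$ at $\nu$ and value $2$ at $\mu$. At any other $\nu'\in A$ its value is $2+\frac12(\gamma_{\nu'},\gamma_\nu)<3$. Every remaining $\chi\in\operatorname{wt}(E)$ has $(\chi,\beta)<1$, hence $(\chi,\beta)\le0$, and so $\langle\chi,\lambda\rangle\le2$. This proves $(**)$ with $m=3$. ∎

**Corollary 9.** *For $q\in X^T$ and $\mu\neq0$, the map $\mathfrak g_\mu\to(T_qX)_\mu$ is surjective.*

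*Proof.* By Proposition 8 and Lemma 5, it suffices to show that $H^1(X,T_X)_{n\mu}=0$ for $n\ge2$. If $n\mu\notin\Pi$, use (H1). Otherwise $|n\mu|^2\ge2$ forces $n\mu\in\Phi$. The bundle in (H2) is then generated by the single section $e_{n\mu}$, so it is zero or trivial. It has no $H^1$ on the flag variety $S$. ∎

## 5. End of the proof of Theorem A

Let $G'\subseteq G$ be the smooth connected normal subgroup generated by the conjugates of $T$. Since $T$ acts trivially on $G/G'$, the Lie algebra of $G'$ contains every $\mathfrak g_\mu$ with $\mu\ne0$.

Let $Z$ be any closed $G'$-orbit. Its set of $T$-fixed points is finite and nonempty. So for $z\in Z^T$, the space $T_zZ$ has no zero weight. Corollary 9 gives
$$\operatorname{Lie}(G')\cdot z=T_zZ=\bigoplus_{\mu\ne0}(T_zX)_\mu.\tag{5.1}$$
In particular $Z$ has smooth stabilizers and is a flag variety.

If $X^T$ is finite, (5.1) gives $Z=X$, and we are done. In general two more steps are needed.

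*The group $G'$ is semisimple.* By (5.1), the normal bundle $N$ of $Z$ has only weight zero at fixed points. Let $\lambda$ be generic, with source $z$ in $Z$. Lemma 1(b) for $\lambda$ and $-\lambda$ gives
$$H^0(Z,N)\cong N_z,\qquad H^1(Z,N)=0.$$
So the Hilbert scheme of $X$ is smooth at $[Z]$, and $T$ acts trivially on its tangent space there. Therefore $T$ acts trivially on the irreducible component through $[Z]$. The conjugates of $T$ in $G$ are maximal tori of $G'$, hence are conjugate in $G'$. It follows that $G'$ acts trivially on this component too.

The map from the universal family to $X$ is étale at $([Z],z)$. Thus the members near $Z$ cover a dense subset of $X$. They are $G'$-stable, smooth and connected, and lie in the open set where $G'$-orbits have dimension at least $\dim Z$. Each is consequently a complete $G'$-orbit. The solvable radical of $G'$ acts trivially on every complete orbit, hence on $X$. So it is trivial.

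*The action is transitive.* Let $S$ be the source of $\lambda$ in $X$, and let $s\in S$. As $T_sX$ has no negative $\lambda$-weights, all root subgroups of $G'$ of negative $\lambda$-weight fix $s$. So $s$ is fixed by a Borel subgroup, and its orbit is closed.

By (5.1), its stabilizer is a smooth parabolic subgroup $P$, determined by the nonzero weights of $T_sX$. These weights do not depend on $s\in S$. We obtain a morphism
$$a:G'/P\times S\to X,\qquad(gP,s)\mapsto gs.$$
It is étale along $\{P\}\times S$ by (5.1), hence everywhere by equivariance. Being proper, it is finite.

Every point of $a^{-1}(S)$ is $T$-fixed and has no negative tangent $\lambda$-weights. It therefore lies in the source $\{P\}\times S$. Thus $a$ has degree one, and $X\cong G'/P\times S$.

If the flag variety $S$ had positive dimension, a nontrivial torus of its automorphisms would enlarge $T$. Since $T$ is maximal, $S$ is a point and $X=G'/P$. ∎

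## 6. Proofs of Theorem C and Corollary D

Now $k=\mathbb C$. A *slice* will mean a component of $X^{T'}$ for a subtorus $T'\subset T$ of codimension one. Slices have nef tangent bundles.

*Proof of Theorem C.* We first show that a slice $Y$ containing a simply connected component $F$ of $X^T$ is Fano.

By [DPS, Main Theorem], $Y$ has a finite étale cover $\tilde Y$ whose Albanese map is a smooth fibration with Fano fibres. If the Albanese variety is nonzero, then $\tilde Y$ carries a nowhere vanishing holomorphic $1$-form $\omega$.

Lift to $\tilde Y$ both $F$ and the vector field $v$ of a generic cocharacter. The function $\omega(v)$ is constant and vanishes on $F$, so it is zero. Differentiating at $q\in F$ shows that $\omega_q$ kills the image of $d_qv$, which is a complement to $T_qF$. Also $\omega|_F=0$, since $F$ is projective and simply connected. Thus $\omega_q=0$, a contradiction. Hence $\tilde Y$ and $Y$ are Fano.

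By hypothesis such a slice is a flag variety. All components of $X^T$ in it are then flag varieties, and in particular simply connected.

The source of a generic cocharacter in $X$ is dominated by an open subset of the Fano manifold $X$. It is therefore rationally connected, hence simply connected. Every fixed point is joined to it by a chain of descending curves, and each such curve lies in a slice. Following these chains from the source, we find that every component of $X^T$ is simply connected. Every slice contains one of these components, and every component lies in a slice. So all slices and all components of $X^T$ are flag varieties.

Finally, let $F$ be a component of $X^T$ and $\mu\neq0$. The bundle $(T_X|_F)_\mu$ is a summand of $T_Y|_F$, where $Y$ is the slice for $(\ker\mu)^0$ containing $F$. It is thus globally generated, and Theorem A applies. ∎

*Proof of Corollary D.* (a) If a torus of dimension at least two acts faithfully, every slice has smaller dimension than $X$. Apply Theorem C.

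(b) Let the acting group have Borel subgroup $B$ and maximal torus $T\subseteq B$, and let $c$ be the complexity. If the group is trivial, then $\dim X=c\le4$ and the result is known. Otherwise let $Y$ be a slice, for a subtorus $T'$.

At most one positive root is trivial on $T'$. For $y\in Y$, the tangent space of $(By)^{T'}$ at $y$ is a quotient of $(\operatorname{Lie}B)^{T'}/\operatorname{Lie}T'$. So every $B$-orbit meets $Y$ in dimension at most $2$, and at most $1$ if the group is a torus.

By Vinberg's theorem [Vi] (see also [Kn2, §2]), general $B$-orbits in any irreducible $B$-stable subvariety of $X$ have codimension at most $c$ in that subvariety. Apply this to $\overline{BY}$, and restrict its rational quotient by $B$ to $Y$. This gives $\dim Y\le c+2$, and $\dim Y\le c+1$ for a torus.

Under either hypothesis, all slices have dimension at most five. The conjecture is known in those dimensions [Ka], so Theorem C applies. ∎
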